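# Complete insensitization and loss of backward uniqueness for the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Navier–Stokes equations in a bounded domain with Dirichlet conditions and unknown initial state. We construct a single control which brings every Leray–Hopf solution of small initial energy exactly to rest at time $T$. It is supported in an arbitrary open set and is arbitrarily small in $L^1(0,T;L^2)$. Every later observation is then independent of the missing data, at finite amplitude. In particular, backward uniqueness fails for forced Leray–Hopf solutions. We first build a time-periodic flow that amplifies perturbations in a prescribed way. Tiny copies of it then make the linearized system imitate a feedback, and an iteration treats the nonlinear system.

## 1 Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected open set with $C^\infty$ boundary, and let $\omega\subset\Omega$ be open and nonempty. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$, and set
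$$V=\{y\in H^1_0(\Omega)^3:\ \operatorname{div}y=0\},\qquad H=\{y\in L^2(\Omega)^3:\ \operatorname{div}y=0,\ y\cdot n=0\text{ on }\partial\Omega\},$$
with $\|y\|_V=\|\nabla y\|$. Consider the system with incomplete data
$$
\begin{cases}
y_t-\Delta y+(y,\nabla)y+\nabla\pi=f+v\mathbf 1_\omega,\quad \operatorname{div}y=0&\text{in }\Omega\times(0,\infty),\\
y=0&\text{on }\partial\Omega\times(0,\infty),\\
y_{|t=0}=y^0+\tau\widehat y^0&\text{in }\Omega ,
\end{cases}\tag{1.1}
$$
where $\tau\in\mathbb R$ and the unit vector $\widehat y^0\in H$ are unknown.

J.-L. Lions [19] asked for controls $v$ that hide the unknown term from an observation $J(y)$, called a sentinel, in the sense that $\partial_\tau J(y)_{|\tau=0}=0$ for every $\widehat y^0$. Gueye [15] obtained such controls for $J(y)=\frac12\iint_{\mathcal O\times(0,T)}|y|^2$ when $y^0=0$, $\omega\cap\mathcal O\ne\emptyset$, and $f$ is small in a weighted space. This concerns one derivative of one functional. Here we ask whether a control can remove the unknown data from the flow itself.

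A *Leray–Hopf solution* is a weak solution of (1.1), weakly continuous in $H$ and in $L^2_{loc}([0,\infty);V)$, such that
$$\tfrac12\|y(t)\|^2+\int_s^t\|\nabla y\|^2\le\tfrac12\|y(s)\|^2+\int_s^t\langle f+v\mathbf 1_\omega,y\rangle\qquad\forall t>s,$$
for $s=0$ and for almost every $s>0$. We call such times $s$ *good*. These solutions exist for forces in $L^1_{loc}([0,\infty);L^2)$. Weak–strong uniqueness holds from every good time (see [24]).

Fix once and for all $p,q\geq1$ with $3/p+2/q>3$, and put
$$\|v\|_*=\|v\|_{L^1_tL^2_x}+\|v\|_{L^2_tL^{6/5}_x}+\|v\|_{L^q_tL^p_x}.$$
This norm dominates that of $L^2_tH^{-1}_x$. Our main result is the following.

**Theorem 1.1.** *Let $f=0$ and $T,\varepsilon>0$. There exist $r>0$ and a control $v$ with the following properties.*

1. *The control is supported in $\omega$, is smooth for $t<T$, vanishes for $t\ge T$, and satisfies $\|v\|_*\le\varepsilon$.*
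2. *Every Leray–Hopf solution of (1.1) with $\|y(0)\|\le r$ satisfies $y(t)=0$ for all $t\geq T$.*

*For $T,\varepsilon\le1/2$ one can take $r=\varepsilon^Ce^{-C/T^8}$, with $C=C(\Omega,\omega,p,q)$.*

The same $v$ works for all these initial states, and nothing is measured. On an unbounded time interval no smallness is needed.

**Theorem 1.2.** *Let $f=0$ and $\varepsilon>0$. There exist a control $v$ supported in $\omega$, with $\|v\|_*\le\varepsilon$ on $(0,\infty)$, and times $T_k\to\infty$ with the following property. All Leray–Hopf solutions with $\|y(0)\|\le k$ vanish at time $T_k$ and coincide on $[T_k,\infty)$.*

**Remark 1.1.** The singularity of $v$ at time $T$ cannot be avoided. Two strong solutions on $[0,T]$ with the same force in $L^2_tL^2_x$ that agree at time $T$ agree at time $0$ [4]. The condition $3/p+2/q>3$ describes the spaces of forces that are supercritical for the Navier–Stokes scaling.

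**Remark 1.2.** The result is nonlinear in nature. For the Stokes system, the difference of two solutions does not depend on the control. Dimension three is what makes the energy class of forces supercritical. We claim nothing about the unforced equations, and we do not treat forces $f$ that act before the solutions have merged.

Two consequences follow at once.

**Corollary 1.** *Given $R,\varepsilon>0$, there exist $T_0>0$ and a control with $\|v\|_*\le\varepsilon$ such that the following holds. If $f$ vanishes for $t<T_0$ and $\|y^0\|+|\tau|\le R$, then after $T_0$ every Leray–Hopf solution of (1.1) is a Leray–Hopf solution starting from rest with force $f$. As long as the latter is unique, every sentinel computed after $T_0$ is independent of $y^0$, $\tau$ and $\widehat y^0$. Any $T_0>0$ can be prescribed if $R$ is small enough.*

**Corollary 2.** *Backward uniqueness fails for Leray–Hopf solutions with forces in $L^1_tL^2_x\cap L^2_tH^{-1}_x$. For the force of Theorem 1.1, each datum in a ball of $V$ generates a unique Leray–Hopf solution, which is strong on $[0,T)$. All these solutions coincide at time $T$.*

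We now place these results in the literature. For the heat equation, approximate and exact insensitizing controls go back to [6] and [10]. Obstructions for nonzero initial data are studied in [11], and approximate results with disjoint regions are given in [17]. For fluids, the Stokes system is treated in [14] and the Navier–Stokes system in [15]. Controls with vanishing components are obtained in [7, 8]. All these works concern first-order insensitivity of a given sentinel.

Local null controllability is classical [12], but there the control depends on the initial state. Finite-time stabilization, obtained in two dimensions in [25], uses a feedback.

Backward uniqueness for regular solutions is due to Bardos and Tartar [4]. Counterexamples are known for linear parabolic equations with rough coefficients [22]. Albritton, Brué and Colombo [2, 3] showed that *forward* uniqueness fails for Leray–Hopf solutions with forces in $L^1_tL^2_x$. Corollary 2 is a backward counterpart in the same class, and to our knowledge it is the first one. We share with [2] the idea that an instability at small scales costs little energy. Our instability is constructed differently, and the difference of two solutions has to be cancelled in the whole domain.

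Several other ideas are borrowed:

- Generating new directions by Lie brackets is the method of [1]. For Galerkin truncations, brackets of linearized convection operators were studied in [5].
- The mean stress in Step 2 of Proposition 3.1 is related to the anisotropic kinetic alpha effect [13].
- Proposition 4.1 uses the bookkeeping of multiple scattering theory.
- Alternating the cancellation of low modes with free decay is the strategy of Lebeau and Robbiano [18]. We use its impulsive form [23]; see [21] for related time iterations.

Section 2 collects estimates for the Stokes semigroup. Section 3 constructs the amplifying flow. Section 4 deals with the linearized system, and Section 5 proves the theorems.

## 2 Technical results

Let $\mathbb P$ be the projection onto $H$, $A$ the Stokes operator and $E(t)=e^{-tA}$. We use freely that $D(A^k)\subset H^{2k}(\Omega)^3$ and $\|A^kE(t)\|\le C_kt^{-k}$. The span of the eigenfunctions with eigenvalue at most $\mu$ is $H_\mu$, and $\Pi_\mu$ is the projection onto it. On $\mathbb R^3$, we write $H_0$ for the divergence-free fields in $L^2$ and $\mathbb P_0$ for the projection onto $H_0$.

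The symmetric $3\times3$ matrices form the space $\mathrm{Sym}$, and the traceless ones form $\mathrm{Sym}_0$. We set
$$D\varphi=\nabla\varphi+\nabla\varphi^t,\qquad (a\odot b)_{ij}=a_ib_j+a_jb_i .$$
The symbol $a\otimes b$ denotes the map $\psi\mapsto\langle\psi,b\rangle a$. In particular, for $S\in\mathrm{Sym}$ and $e\in\mathbb R^3$, $S\otimes e$ is the map $\psi\mapsto(e\cdot\psi)S$.

Our only input from control theory is the following estimate.

**Lemma 2.1.** *Let $B$ be a ball with $\overline B\subset\Omega$. There is $C>0$ such that*
$$\|E(T)\varphi\|^2\le e^{C/T^5}\int_0^T\|\operatorname{curl}E(t)\varphi\|^2_{L^2(B)}\,dt\qquad\forall\varphi\in H,\ 0<T\le1 .$$

This follows from the Carleman estimate [15, Proposition 3.1], with zero source and with the parameter $s$ equal to a fixed multiple of $T^5$. One combines it with the decay of the energy and with $\|\psi\|\le C\|\operatorname{curl}\psi\|$ on $V$. The case of zero source goes back to [14].

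We need a version at a single time. It is a variant of the spectral inequality of [9], with a weaker observation and a worse exponent.

**Lemma 2.2.** *Let $B$ be as above. For $\mu$ large and $\varphi\in H_\mu$,*
$$\|\varphi\|\le e^{C\mu^{6/7}}\|\operatorname{curl}\varphi\|_{L^2(B)},\qquad \|\varphi\|\le e^{C\mu^{6/7}}\|D\varphi\|_{L^2(B)} .$$

**Proof of Lemma 2.2.** Let $\|\varphi\|=1$, $\zeta=\operatorname{curl}\varphi$ and $\delta=\|\zeta\|_{L^2(B)}$. We have $\operatorname{curl}A^k\varphi=(-\Delta)^k\zeta$. Hence $\|\Delta^k\zeta\|\le\mu^{k+1/2}$, and $\operatorname{curl}\cosh(s\sqrt A)\varphi$ is harmonic in $(s,x)$. The interior estimates for harmonic functions give
$$|\partial^\alpha\zeta|\le C^{|\alpha|+1}|\alpha|!\,e^{2\sqrt\mu}\quad\text{in }B.$$
Take a nonnegative Gevrey cutoff $\chi$ supported in $B$ and equal to $1$ on a smaller ball $B'$. For $k\geq1$,
$$\|\Delta^k\zeta\|^2_{L^2(B')}\le\int\zeta\cdot\Delta^k(\chi\Delta^k\zeta)\le\delta\,e^{2\sqrt\mu}(Ck)^{Ck}.$$

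Choose $T=\mu^{-1/6}$ and $K=\lceil C_1\mu^{5/6}\rceil$ with $C_1\ge e^2$. Split the series $\operatorname{curl}E(t)\varphi=\sum_k t^k\Delta^k\zeta/k!$ at $k=K$. For $t\le T$, the tail is at most $\mu^{1/2}e^{-K}$. Since $\|E(T)\varphi\|\ge e^{-\mu^{5/6}}$, Lemma 2.1 on $B'$ yields
$$1\le e^{C\mu^{5/6}}\Big(\delta^{1/2}e^{\sqrt\mu}(CK)^{CK}+\mu^{1/2}e^{-K}\Big),$$
with $C$ independent of $C_1$. For $C_1$ large, the last term contributes less than $1/2$. This proves the first inequality.

Now apply the first inequality to $A\varphi\in H_\mu$. Since $\operatorname{curl}A\varphi=-\operatorname{curl}\operatorname{div}D\varphi$,
$$1\le Ce^{C\mu^{6/7}}\|D\varphi\|_{H^2(B)}\le Ce^{C\mu^{6/7}}\|D\varphi\|_{L^2(B)}^{1/2}\|\varphi\|_{H^5}^{1/2}.$$
As $\|\varphi\|_{H^5}\le C\mu^3$, the second inequality follows. ∎

We next describe the flow produced by a stress $\Sigma$ with values in $\mathrm{Sym}$. On $\mathbb R^3$, the operator $e^{t\Delta}\mathbb P_0\operatorname{div}$ has a convolution kernel $G_0(t,x)$, which is a derivative of the Oseen tensor. It satisfies $|G_0(t,x)|\le C|x|^{-4}$ and is smooth up to $t=0$ for $x\neq0$. Its value there is
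$$\Gamma_0(x)S:=G_0(0,x)S=\frac1{4\pi}\nabla\Big(S:\nabla^2\frac1{|x|}\Big).$$
For $S\in\mathrm{Sym}_0$ and $|x|=1$, this equals $\frac3{4\pi}\big(2Sx-5(x\cdot Sx)x\big)$. Thus $\Gamma_0(x):\mathrm{Sym}_0\to\mathbb R^3$ is onto for every $x\ne0$.

Fix a ball $\omega_0$ with $\overline\omega_0\subset\omega$. For $x,y\in\omega_0$, let $G(t,x,y)$ be the kernel of $E(t)\mathbb P\operatorname{div}$. It annihilates multiples of the identity matrix.

**Lemma 2.3.** *For $0\le t\le1$ we have $G(t,x,y)=G_0(t,x-y)+G_1(t,x,y)$. The function $G_1(t)$ is bounded in $C^1(\omega_0\times\omega_0)$, and $|G_1(t)-G_1(0)|\le Ct^{1/4}$.*

**Proof of Lemma 2.3.** Let $\Sigma\in C_c^\infty(\omega_0;\mathrm{Sym})$ with $\|\Sigma\|_{H^{-4}}\le1$. Write $e^{t\Delta}\mathbb P_0\operatorname{div}\Sigma=\operatorname{curl}\Psi$, where
$$\Psi=(-\Delta)^{-1}\operatorname{curl}e^{t\Delta}\operatorname{div}\Sigma .$$
The field $\Psi$ solves the heat equation. Away from $\overline\omega_0$, all its derivatives are bounded up to $t=0$.

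Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\overline\omega_0$, and put
$$z=E(t)\mathbb P\operatorname{div}\Sigma-\operatorname{curl}(\chi\Psi).$$
Then $z$ solves the Stokes system with a bounded smooth force supported in $\operatorname{supp}\nabla\chi$. Its initial value $z_0=\mathbb P\operatorname{curl}((1-\chi)\Psi(0))$ is bounded in every $C^k(\overline\Omega)$.

Kato's boundary corrector [16] of width $h$ splits $z_0$ into a part of size $Ch^{-1/2}$ in $V$ and a part of size $Ch^{1/2}$ in $H$. Taking $h=t^{1/2}$ gives $\|z(t)-z_0\|\le Ct^{1/4}$.

Near $\overline\omega_0$, $\operatorname{curl}z$ solves the heat equation with zero initial value. By interior regularity it is $O(t)$ in every $C^k$ there. The interior div–curl estimate now gives $\|z(t)-z_0\|_{C^1(\omega_0)}\le Ct^{1/4}$. By density, these bounds extend to Dirac masses and their first derivatives, which proves the lemma. ∎

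Set $\Gamma(x,y)=G(0,x,y)=\Gamma_0(x-y)+O(1)$. We fix two small nearby cubes $\omega_1,\omega_2$ with disjoint closures in $\omega_0$, together with $e_*\in\mathbb R^3$ and $S_*\in\mathrm{Sym}_0$, such that
$$e_*\cdot\Gamma(x,y)S_*\ge1\qquad\text{on }\overline\omega_1\times\overline\omega_2 .\tag{2.1}$$

## 3 An amplifying cell

In this section we work in $\mathbb R^3$, and $\mathbb B$ is the unit ball. Let $w(x,t)$ be smooth, divergence-free and supported in $\mathbb B$. Given an integer $n\geq1$ and an *incident field* $\psi^{in}\in L^\infty(\mathbb B\times(0,n))^3$, let $\phi$ be the energy solution of
$$\phi_t-\Delta\phi+\mathbb P_0\operatorname{div}\sigma=0,\qquad\sigma=w\odot(\psi^{in}+\phi),\qquad\phi(0)=0 .\tag{3.1}$$
The *response* of the cell is the traceless part of $-\int_0^n\!\int\sigma\,dx\,dt$.

For constant incident fields, the response defines an element of $\mathcal T=\operatorname{Hom}(\mathbb R^3,\mathrm{Sym}_0)$. Replacing $w$ by $Rw(R^{-1}x,t)$, with $R\in O(3)$, changes this element $\mathsf T$ into
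$$\mathsf T^R:e\mapsto R\,(\mathsf TR^{-1}e)\,R^{-1}.$$
Note that $\mathsf T^{-I}=-\mathsf T$.

**Theorem 3.1.** *There exist such a field $w$, which is $1$-periodic in time and vanishes near integer times, and a number $\lambda>1$, with the following properties.*

*(i) For $0\le s\le n$,*
$$\int_0^s\|\sigma\|_{L^1}\,dt\le Cn\lambda^s\sup_{0<t<n}\lambda^{-t}\|\psi^{in}(t)\|_{L^\infty}.$$

*(ii) Write the response to a constant field $e$ as $\lambda^n\mathsf T_ne$. Then $\mathsf T_n$ converges to a tensor $\mathsf T$ such that the $\mathsf T^R$, $R\in O(3)$, span $\mathcal T$.*

The proof has two steps. We first produce a rank-one operator with inviscid flows. We then repeat it periodically in the presence of viscosity.

### 3.1 A rank-one operator

Let $H^\infty=H_0\cap\bigcap_kH^k$. For divergence-free $W\in C_c^\infty(\mathbb B)^3$, define
$$\mathcal B_W\psi=\mathbb P_0\operatorname{div}(W\odot\psi)=\big((W,\nabla)\psi-(\psi,\nabla)W\big)+2\,\mathbb P_0(\psi,\nabla)W .$$
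The first term on the right generates the transport of vector fields by the flow of $W$, and the second is bounded. So $\mathcal B_W$ generates a strongly continuous group on each $H_0\cap H^k$. Its formal adjoint is $\mathcal B_W^*\varphi=-\mathbb P_0(D\varphi\,W)$.

Let $\mathcal G$ be the closure, in the norm of $\mathcal L(H_0)$, of the group generated by the operators $e^{\mathcal B_W}$. Fix balls $B_1,B_2$ with disjoint closures in $\mathbb B$. We take them so small that some coefficient $e\cdot\Gamma_0(x-y)S$ does not vanish on $B_1\times B_2$.

**Proposition 3.1.** *Let $a=\mathbb P_0\operatorname{div}\Sigma$ and $b=\mathbb P_0\beta$, with $\Sigma\in C_c^\infty(B_1;\mathrm{Sym})$ and $\beta\in C_c^\infty(B_2)^3$. If $\langle a,b\rangle=0$, then $I+a\otimes b\in\mathcal G$.*

**Proof of Proposition 3.1.** Let $\mathfrak K$ be the set of compact operators $K$ such that $e^{tK}\in\mathcal G$ for all real $t$. By the Lie product formula, $\mathfrak K$ is a closed linear space. It is invariant under conjugation by the $e^{\mathcal B_W}$.

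The dual of the space of compact operators is the trace class. Hence a compact operator belongs to $\mathfrak K$ as soon as it is the weak operator limit of a bounded sequence in $\mathfrak K$. Since $(a\otimes b)^2=0$, it suffices to prove that $a\otimes b\in\mathfrak K$.

*Step 1: commutators.* Let $\mathcal S$ be the class of compact operators $K$ such that $K$ and $K^*$ map $H_0$ into $H^\infty$. This class is stable under left and right multiplication by $\mathcal B_W$. Differentiating $e^{s\mathcal B_W}Ke^{-s\mathcal B_W}$ in norm at $s=0$, we get
$$K\in\mathfrak K\cap\mathcal S\ \Longrightarrow\ [\mathcal B_W,K]\in\mathfrak K\cap\mathcal S .\tag{3.2}$$

Let $W_i$ be supported in $B_i$, and write $\mathcal B_i=\mathcal B_{W_i}$. The kernel of $\mathbb P_0$ is smooth off the diagonal, so $K=[\mathcal B_1,\mathcal B_2]$ belongs to $\mathcal S$. On $H^\infty$ we have
$$e^{s\mathcal B_1}\mathcal B_2e^{-s\mathcal B_1}=\mathcal B_2+K_s,\qquad K_s=\int_0^se^{s'\mathcal B_1}Ke^{-s'\mathcal B_1}\,ds' .$$
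Thus $e^{t(\mathcal B_2+K_s)}e^{-t\mathcal B_2}\in\mathcal G$. By Duhamel's formula and the compactness of $K_s$, this operator equals $I+tK_s+o(t)$ in norm. Replacing $t$ by $t/k$ and taking $k$-th powers shows that $K_s\in\mathfrak K$. Since $K_s/s\to K$ in norm, $K\in\mathfrak K$.

By (3.2) and the Jacobi identity, it follows that
$$\big[[\mathcal B_{W_1},\mathcal B_{W_1'}],[\mathcal B_{W_2},\mathcal B_{W_2'}]\big]\in\mathfrak K\qquad\text{if }W_i,W_i'\text{ are supported in }B_i.\tag{3.3}$$

*Step 2: high frequencies.* For $c\in C_c^\infty(\mathbb B;\operatorname{Hom}(\mathbb R^3,\mathrm{Sym}))$, put $L_c\psi=\mathbb P_0\operatorname{div}(c\psi)$. We claim that
$$[L_{c_1},L_{c_2}]\in\mathfrak K\qquad\text{if }c_i\text{ is supported in }B_i .\tag{3.4}$$

Take orthogonal unit vectors $\xi,\nu$ and functions $\chi,\chi'\in C_c^\infty(B_1)$. For a scalar function $h$, the field
$$\mathcal C(h)=(\xi\cdot\nabla h)\nu-(\nu\cdot\nabla h)\xi$$
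is divergence-free. With $\vartheta=k\,\xi\cdot x$, define
$$W_k=\mathcal C(k^{-3/2}\chi\sin\vartheta),\qquad W_k'=\mathcal C(-k^{-3/2}\chi'\cos\vartheta).$$
Up to $O(k^{-3/2})$, these fields equal $k^{-1/2}\chi\nu\cos\vartheta$ and $k^{-1/2}\chi'\nu\sin\vartheta$.

Let $\psi\in H^\infty$ with $\|\psi\|_{C^2(B_1)}\le1$. Then $\mathcal B_{W_k}\psi=Z_k+\mathbb P_0r_k$, where $\|r_k\|\le Ck^{-1/2}$, $\|r_k\|_{H^1}\le Ck^{1/2}$ and
$$Z_k=\mathcal C\big(k^{-1/2}\chi\,(\xi\cdot\psi)\cos\vartheta\big)=-k^{1/2}\chi\,(\xi\cdot\psi)\,\nu\sin\vartheta+O(k^{-1/2}).$$
We have $\xi\cdot W_k'=O(k^{-3/2})$ and $\xi\cdot Z_k=O(k^{-1/2})$. Hence $(W_k',\nabla)Z_k$ and $(Z_k,\nabla)W_k'$ are bounded, and so is $\|\mathcal B_{W_k'}\mathbb P_0r_k\|$. Moreover,
$$W_k'\odot\mathcal B_{W_k}\psi\rightharpoonup-\chi\chi'(\xi\cdot\psi)\,\nu\nu^t .$$
Exchanging $W_k$ and $W_k'$ gives the opposite limit. Therefore $C_k=[\mathcal B_{W_k},\mathcal B_{W_k'}]$ satisfies
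$$\|C_k\psi\|\le C\|\psi\|_{C^2(B_1)},\qquad C_k\psi\rightharpoonup L_c\psi,\qquad c=2\chi\chi'\,(\nu\nu^t)\otimes\xi .$$
The formula for $\mathcal B_W^*$ gives directly $\|C_k^*\psi\|\le C\|\psi\|_{C^2(B_1)}$.

Let $M$ be an operator $[\mathcal B_{W_2},\mathcal B_{W_2'}]$ or $L_{c_2}$, with coefficients supported in $B_2$. Then $M$ and $M^*$ are bounded from $H_0$ to $C^2(B_1)$. Hence $[C_k,M]$ is bounded in $\mathcal L(H_0)$ and converges weakly to the compact operator $[L_c,M]$. We pass to the limit in (3.3), first in $B_1$ and then in $B_2$. This proves (3.4) for coefficients of the special form above.

The coefficients $\chi\, I\otimes e$ give $L_c=0$. So it remains to check that the tensors $(\nu\nu^t)\otimes\xi$ with $\nu\perp\xi$, together with the tensors $I\otimes e$, span $\operatorname{Hom}(\mathbb R^3,\mathrm{Sym})$. An element orthogonal to all of them is a triple of traceless quadratic forms $(q_1,q_2,q_3)(\nu)$ that is parallel to $\nu$ for every $\nu$. Then $q_j(\nu)=\nu_j\,(e\cdot\nu)$ for some vector $e$. The trace of $q_j$ is $e_j$, so $e=0$. This proves (3.4).

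*Step 3: duality.* Let $Z$ be a trace class operator such that $\operatorname{tr}(ZK)=0$ for all $K\in\mathfrak K$. For $S\in\mathrm{Sym}$ and $e\in\mathbb R^3$, define a distribution $\Theta(S,e)$ on $B_1\times B_2$ by
$$\langle\Theta(S,e),h\rangle=\operatorname{tr}(ZK_h),\qquad K_h\psi=\mathbb P_0\operatorname{div}_x\Big(S\int h(x,y)\,e\cdot\psi(y)\,dy\Big).$$
Define $\Theta'(S,e)$ in the same way, with the roles of $x\in B_1$ and $y\in B_2$ exchanged. Applying (3.4) to $c_i=\chi_i\,S_i\otimes e_i$, with arbitrary $\chi_i\in C_c^\infty(B_i)$, gives
$$\big(e_1\cdot\Gamma_0(x-y)S_2\big)\,\Theta(S_1,e_2)=\big(e_2\cdot\Gamma_0(y-x)S_1\big)\,\Theta'(S_2,e_1).$$
By the choice of the balls, and because $\Gamma_0$ is odd, there is a scalar distribution $m$ such that
$$\Theta(S,e)=m\,e\cdot\Gamma_0(y-x)S,\qquad\Theta'(S,e)=m\,e\cdot\Gamma_0(x-y)S .$$

Elements of $H_0$ are divergence-free, so the vector distribution $e\mapsto\Theta(S,e)$ is divergence-free in $y$. The same is true of $\Gamma_0(y-x)S$. Hence $\nabla_ym\cdot\Gamma_0(y-x)S=0$ for all $S$. Since $\Gamma_0$ is onto, $\nabla_ym=0$. The same argument for $\Theta'$ gives $\nabla_xm=0$. Thus $m$ is constant, and
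$$\operatorname{tr}(Z\,a\otimes b)=m\langle a,b\rangle=0 .$$
The Hahn–Banach theorem gives $a\otimes b\in\mathfrak K$. ∎

### 3.2 The periodic flow and conclusion

**Proof of Theorem 3.1.** Under $SO(3)$, the space $\mathcal T$ is the sum of three irreducible subspaces, of dimensions $3$, $5$ and $7$. The orbit of a tensor spans $\mathcal T$ exactly when its three components are nonzero, which is an open condition. Each component of $S\otimes e$ is a nonzero bilinear function of $(S,e)$. So we can fix $S_0\in\mathrm{Sym}_0$ and $e_0\in\mathbb R^3$ such that the orbit of $S_0\otimes e_0$ spans $\mathcal T$.

Choose $\Sigma\in C_c^\infty(B_1;\mathrm{Sym})$ with $\int\Sigma=S_0$, and let $a=\mathbb P_0\operatorname{div}\Sigma$. Outside $\overline B_1$, the field $a$ is analytic and curl-free. It behaves like $\Gamma_0(x)S_0$ at infinity, so it is not constant on $B_2$. The field $\operatorname{curl}e^\Delta a$ is analytic and not identically zero.

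Hence $a$, $e^\Delta a$ and the three coordinate vectors are linearly independent on $B_2$. We can therefore choose $\beta\in C_c^\infty(B_2)^3$ such that, with $b=\mathbb P_0\beta$,
$$\int\beta=e_0,\qquad\langle a,b\rangle=0,\qquad\langle e^\Delta a,b\rangle=1 .$$
Put $\tilde a=e^{\Delta/2}a$ and $\tilde b=e^{\Delta/2}b$. Then $\tilde a\otimes\tilde b$ is a projection of rank one.

Let $N$ be large. By Proposition 3.1, some finite product $g$ of operators $e^{\mathcal B_W}$ satisfies
$$\|g-I-Na\otimes b\|\le1 .$$
Write $g$ as the time-one map of $\psi_s+\mathcal B_{\mathcal W(s)}\psi=0$, where $\mathcal W\in C_c^\infty(\mathbb B\times(0,1))^3$ is divergence-free. For small $\delta>0$, let $w$ be the $1$-periodic extension of $\delta^{-1}\mathcal W(x,(t-\frac12)/\delta)$.

Let $g_\delta$ be the propagator of $\psi_t-\Delta\psi+\mathcal B_w\psi=0$ on $[\frac12,\frac12+\delta]$. An energy estimate gives
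$$\|g_\delta\psi-g\psi\|\le C_g\,\delta\,\|\psi\|_{H^2}.\tag{3.5}$$

We attach three bounded linear maps to one period.

- The map $\mathcal M=e^{(1/2-\delta)\Delta}g_\delta e^{\Delta/2}$ is the propagator on $[0,1]$.
- The map $\mathcal I:\mathbb R^3\to H_0$ sends a constant incident field to $\phi(1)$ in (3.1).
- The map $\mathcal R:H_0\to\mathrm{Sym}_0$ sends $\psi(0)$ to the traceless part of $-\int_0^1\!\int w\odot\psi$, where $\psi$ solves the homogeneous equation.

To compute $\mathcal Ie$, take a divergence-free $\tilde e\in C_c^\infty$ equal to $e$ on $\mathbb B$. Then $\phi+\tilde e$ solves the homogeneous equation up to the source $-\Delta\tilde e$. Hence $\phi(\frac12+\delta)=(g-I)\tilde e+O(\delta)$.

To compute $\mathcal R$, let $S\in\mathrm{Sym}_0$ and test the equation against a divergence-free $\varphi_S\in C_c^\infty$ equal to $Sx$ on $\mathbb B$. With (3.5), this gives
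$$\mathcal R\psi:S=-\langle(g-I)e^{\Delta/2}\psi,\varphi_S\rangle+O(\delta)\|\psi\| .$$
Note that $\langle\tilde e,b\rangle=e\cdot e_0$ and $\langle a,\varphi_S\rangle=-S_0:S$.

Choose $\delta$ small depending on $N$. As $N\to\infty$, we obtain, in operator norm,
$$N^{-1}\mathcal M\to\tilde a\otimes\tilde b,\qquad N^{-1}\mathcal I\to\tilde a\otimes e_0,\qquad N^{-1}\mathcal R\to S_0\otimes\tilde b .$$
Thus, for large $N$, the operator $\mathcal M$ has a simple real eigenvalue $\lambda\sim N$. The rest of its spectrum lies in $\{|z|\le\lambda/2\}$. Its spectral projection $\Pi$ tends to $\tilde a\otimes\tilde b$, so
$$\mathsf T:=(\lambda-1)^{-2}\mathcal R\,\Pi\,\mathcal I\longrightarrow S_0\otimes e_0 .$$
We fix $N$ so large that the orbit of $\mathsf T$ spans $\mathcal T$.

For a general incident field, the energy estimate on one period gives
$$\|\phi(k+1)-\mathcal M\phi(k)\|\le C\sup_{(k,k+1)}\|\psi^{in}\|_{L^\infty}.$$
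Since $\|\mathcal M^k\|\le C\lambda^k$, we find
$$\|\phi(t)\|\le Cn\lambda^t\sup_{t'}\lambda^{-t'}\|\psi^{in}(t')\|_{L^\infty},$$
and (i) follows. For a constant incident field $e$, we have $\phi(k)=\sum_{j<k}\mathcal M^j\mathcal Ie$. The response is $\sum_{k<n}\mathcal R\phi(k)+O(n)|e|$. Dividing by $\lambda^n$ gives $\mathsf T_n\to\mathsf T$. ∎

The space $\mathcal T$ has dimension $15$, and $\mathsf T_n^{-R}=-\mathsf T_n^R$. So there are $R_1,\dots,R_{30}\in O(3)$ such that, for all large $n$, every $c\in\mathcal T$ can be written as
$$c=\sum_{\alpha=1}^{30}c_\alpha\mathsf T_n^{R_\alpha},\qquad0\le c_\alpha\le C|c| .\tag{3.6}$$

## 4 Contraction for the linear system

A *stirring* on a time interval $I$ is a divergence-free field $W\in C_c^\infty(\omega_0\times I)^3$. It solves the Navier–Stokes system with the control
$$v_W=W_t-\Delta W+(W,\nabla)W .$$
A field $y=W+u$ solves the system with the same control if and only if
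$$u_t+Au+\mathbb P\operatorname{div}(W\odot u)+\mathbb P(u,\nabla)u=0 .\tag{4.1}$$
We denote by $U_W(t,s)$ the propagator of the linear part of (4.1), and set
$$[W]=\|W\|_{L^\infty}+\|\nabla W\|_{L^\infty}+\sup_{s\le t}\|U_W(t,s)\|_{\mathcal L(H)} .$$

We first show that a stirring of very small cost can imitate a sensor in $\omega_2$ connected to a point actuator in $\omega_1$. For $x_*\in\omega_1$ and $S\in\mathrm{Sym}_0$, the actuator $a=\mathbb P\operatorname{div}(S\delta_{x_*})$ is defined by $\langle a,\varphi\rangle=-S:\nabla\varphi(x_*)$. It satisfies
$$\|A^kE(t)a\|\le C_k|S|\,t^{-2-k}.$$

**Proposition 4.1.** *There is $p_1$ such that the following holds for all large $\Lambda$. Let $\Lambda^{-1}\le\theta\le1$, and let $a$ be as above with $|S|\le1$. Let $b\in C_c^\infty(\omega_2)^3$ be divergence-free with $\|b\|\le\Lambda$. Then there is a stirring $W$ on $(0,\theta)$ such that*
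$$\big\|U_W(\theta,0)-E(\theta)-E(\tfrac\theta2)a\otimes E(\tfrac\theta2)b\big\|_{\mathcal L(H)}\le\Lambda^{-1},\qquad\|v_W\|_*\le\Lambda^{-1},\qquad[W]\le\Lambda^{p_1}.$$

**Proof of Proposition 4.1.** We use three families of small cells. The first reads the perturbation in $\omega_2$ and emits a strong signal, which the pressure carries at once to $\omega_1$. The second cancels that signal after a delay. The third reads the signal in $\omega_1$ before it is cancelled.

*Step 1: the cells.* Put $\eta=\Lambda^{-8}$. Using (2.1), define the $\mathcal T$-valued measures
$$c^1=\eta^{-1}\frac{S_*\otimes b(y)}{e_*\cdot\Gamma(x_*,y)S_*}\,dy,\qquad c^2=-c^1,\qquad c^3=\eta\,(S\otimes e_*)\,\delta_{x_*}.$$
Their masses are at most $C\Lambda^9$.

Let $\rho=\Lambda^{-m}$, where the large constant $m$ will be fixed at the end. Choose an even integer $n$ such that
$$\kappa:=\rho^4\lambda^n\in[\Lambda^{-95},\lambda^2\Lambda^{-95}].$$
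Then $n$ is of order $m\log\Lambda$.

Cut $\omega_1$ and $\omega_2$ into cubes of side comparable to $h=\Lambda^{-26}$. By (3.6), we can write $c^l=\sum_\alpha c^l_\alpha\mathsf T_n^{R_\alpha}$ with nonnegative measures $c^l_\alpha$. In each small cube $Q$, place $\lfloor c^l_\alpha(Q)/\kappa\rfloor$ points of family $l$ and orientation $R_\alpha$.

This gives points $x_i$, indexed by $I_1\cup I_2\cup I_3$, with orientations $R(i)$ and tensors $\mathsf T_i=\mathsf T_n^{R(i)}$. There are at most $C\Lambda^{104}$ points, so we can keep them at mutual distances at least $\ell=\Lambda^{-131}$. For every Lipschitz function $F$,
$$\Big|\sum_{i\in I_l}\kappa\,\mathsf T_iF(x_i)-\int F\,dc^l\Big|\le C(\Lambda^9h+\kappa h^{-3})\|F\|_{\rm Lip}\le C\Lambda^{-17}\|F\|_{\rm Lip}.\tag{4.2}$$

We use the fast time $s=(t-\theta/2)/\rho^2$. Set $s_i=0$, $n/2$ or $n$, according as $i\in I_1$, $I_2$ or $I_3$. Let $W=\sum_iW_i$, where
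$$W_i(x,t)=\rho^{-1}R(i)\,w\big(R(i)^{-1}(x-x_i)/\rho,\ s-s_i\big)\quad\text{for }s_i\le s\le s_i+n,$$
and $W_i=0$ at other times.

From now on, $X\lesssim Y$ means that $X\le\Lambda^kY$ for large $\Lambda$, with $k$ **independent of $m$**. Thus $n$, $\ell^{-1}$ and the number of cells are all $\lesssim1$.

*Step 2: interactions between cells.* Let $\psi_0,\varphi_0\in H$ be unit vectors, and put
$$\psi=U_W(\cdot,0)\psi_0,\qquad\psi^0=E(t)\psi_0,\qquad\varphi=E(\theta-t)\varphi_0 .$$
For $\theta/2\le t\le3\theta/4$, the fields $\psi^0$ and $\nabla\varphi$ are bounded by $C\Lambda^3$ in $C^1_{x,t}$. We write $\bar\psi$ and $\bar\varphi$ for the values of $\psi^0$ and $\varphi$ at $t=\theta/2$.

Let $\sigma_i=W_i\odot\psi$. Denote by $\Sigma_i$ the traceless part of $-\iint\sigma_i\,dx\,dt$, and by $m_i(s)$ the integral $\iint|\sigma_i|\,dx\,dt$ up to fast time $s$.

By Duhamel's formula and Lemma 2.3, on the ball $B(x_i,\rho)$ we have $\psi=\psi_i^{in}+\phi_i$, where $\phi_i=-\int e^{(t-t')\Delta}\mathbb P_0\operatorname{div}\sigma_i\,dt'$ and
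$$\psi_i^{in}=\psi^0-\sum_{j\ne i}\iint G(t-t',x,y)\,\sigma_j\,dy\,dt'-\iint G_1(t-t',x,y)\,\sigma_i\,dy\,dt' .\tag{4.3}$$
After rescaling and rotating, $\phi_i$ solves (3.1) with incident field $\psi_i^{in}$. Introduce the weighted norms
$$|F|_i=\sup_{s_i\le s\le s_i+n}\lambda^{-(s-s_i)}\|F(s)\|_{L^\infty(B(x_i,\rho))},\qquad N_i=|\psi_i^{in}|_i .$$
Theorem 3.1 and linearity give, for $s\geq s_i$ and every constant vector $e$,
$$m_i(s)\lesssim\rho^4\lambda^{\min(s-s_i,\,n)}N_i,\qquad|\Sigma_i-\kappa\mathsf T_ie|\lesssim|\psi_i^{in}-e|_i .\tag{4.4}$$

The kernels in (4.3) are bounded by $C\ell^{-4}$. By (4.4), the term of index $j$ in (4.3) therefore satisfies
$$|\text{term }j|_i\lesssim\rho^4\lambda^{\min(s_i-s_j,\,n)}N_j .$$
If $(i,j)\in I_3\times I_1$, the factor in front of $N_j$ is $\kappa\le1$. In every other case $s_i-s_j\le n/2$, and the factor is at most $\rho^4\lambda^{n/2}\le\rho^2$.

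Let $N'$ be the largest $N_i$ over $I_1\cup I_2$, and $N''$ the largest over $I_3$. Both are finite, and
$$N'\lesssim1+\rho^2(N'+N''),\qquad N''\lesssim1+N'+\rho^2N'' .$$
For $m$ large, this yields $N_i\lesssim1$ and $m_i\lesssim1$ for all $i$.

If $i\in I_1\cup I_2$, we deduce that $|\psi_i^{in}-\bar\psi(x_i)|_i\lesssim\rho$. By (4.4),
$$|\Sigma_i-\kappa\mathsf T_i\bar\psi(x_i)|\lesssim\rho .\tag{4.5}$$

Now let $i\in I_3$. The cells of $I_1$ have stopped when this cell starts. For $j\in I_1$, Lemma 2.3 allows us to replace $G$ in (4.3) by $\Gamma(x_i,x_j)$, with an error $O(\rho+(n\rho^2)^{1/4})$. The terms with $j\notin I_1$ are $\lesssim\rho^2$ in the norm $|\cdot|_i$. Hence, by (4.4) and (4.5),
$$\Big|\Sigma_i-\kappa\mathsf T_i\Big(\bar\psi(x_i)+\sum_{j\in I_1}\Gamma(x_i,x_j)\,\kappa\mathsf T_j\bar\psi(x_j)\Big)\Big|\lesssim\rho^{1/2}.\tag{4.6}$$

*Step 3: conclusion.* Testing the equation of $\psi$ against $\varphi$ gives
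$$\langle\psi(\theta)-E(\theta)\psi_0,\varphi_0\rangle=\sum_i\iint\sigma_i:\nabla\varphi\,dx\,dt .$$
The right-hand side differs from $-\sum_i\Sigma_i:\nabla\bar\varphi(x_i)$ by an amount $\lesssim\rho$. We insert (4.5) and (4.6). For $m$ large, all the errors so far add up to less than $\Lambda^{-2}$.

Next we replace the sums by integrals. By (4.2), this costs at most $C\Lambda^6\Lambda^9\Lambda^{-17}=C\Lambda^{-2}$. The contributions of $c^1$ and $c^2$ in (4.5) cancel. The contribution of $c^3$ is
$$-\big(\eta\,e_*\cdot\bar\psi(x_*)+\langle\bar\psi,b\rangle\big)\,S:\nabla\bar\varphi(x_*)=\langle\bar\psi,b\rangle\langle a,\bar\varphi\rangle+O(\Lambda^{-2}).$$
This proves the first estimate.

The control satisfies $|v_W|\le C\rho^{-3}$. It is supported in a set of volume $\lesssim\rho^3$, during a time $2n\rho^2$. Therefore
$$\|v_W\|_*\lesssim\rho^{1/2}+\rho^{3/p+2/q-3},$$
which is at most $\Lambda^{-1}$ for $m$ large. We now fix $m$.

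Finally, the cells are disjoint, so $\|W\|_{L^\infty}+\|\nabla W\|_{L^\infty}\le C\rho^{-2}$ and $\int\|\nabla W\|_{L^\infty}dt\le Cn$. The energy estimate gives $\|U_W(t,s)\|\le e^{Cn}$, which is bounded by a fixed power of $\Lambda$. ∎

We now combine many such stirrings in order to cancel the low modes.

**Proposition 4.2.** *There is $p_2$ such that the following holds for all large $\Lambda$. With $d=(\log\Lambda)^{-1/8}$, there is a stirring $W$ on $(0,3d)$ such that*
$$\|U_W(3d,0)\|_{\mathcal L(V)}\le\tfrac12\Lambda^{-1},\qquad\|v_W\|_*\le\Lambda^{-1},\qquad[W]\le\Lambda^{p_2}.$$

**Proof of Proposition 4.2.** *Step 1: an impulsive feedback.* Let $\mu=(\log\Lambda)^{8/7}$. Then $e^{C\mu^{6/7}}=\Lambda^{o(1)}$, whereas $e^{-\mu d}$ is smaller than every power of $\Lambda^{-1}$.

Fix nonzero functions $\chi_i\in C_c^\infty(\omega_i)$, and consider the operators on $H_\mu$
$$M_1=-\Pi_\mu\operatorname{div}(\chi_1^2D\,\cdot),\qquad M_2=\Pi_\mu\operatorname{curl}(\chi_2^2\operatorname{curl}\,\cdot).$$
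By Lemma 2.2, they are positive and their inverses have norm at most $\Lambda^{o(1)}$. Define
$$K\psi=\mathbb P\operatorname{div}\Big(\chi_1^2\,D\big[M_1^{-1}M_2^{-1}\Pi_\mu\operatorname{curl}(\chi_2^2\operatorname{curl}\psi)\big]\Big).$$
This operator is bounded on $H$, with $\|K\|\le\Lambda^{o(1)}$ and $\Pi_\mu(I+K)\Pi_\mu=0$. Hence
$$\|E(d)(I+K)E(d)\|\le2(1+\|K\|)e^{-\mu d}\le\Lambda^{-2}.\tag{4.7}$$

Fix an orthonormal basis $(S^\alpha)$ of $\mathrm{Sym}_0$. The stress in $K\psi$ has the form $\sum_\alpha\langle\psi,b^\alpha_x\rangle S^\alpha$ at the point $x\in\omega_1$. Here $b_x^\alpha=\operatorname{curl}(\chi_2^2\operatorname{curl}\varphi^\alpha_x)$ for some $\varphi_x^\alpha\in H_\mu$, and $x\mapsto b^\alpha_x$ is bounded by $\Lambda^{o(1)}$ in $C^1(\omega_1;H^6)$.

A Riemann sum of mesh comparable to $\Lambda^{-3}$ then produces $J\le C\Lambda^9$ pairs $(a_j,b_j)$ as in Proposition 4.1, with $\|b_j\|_{H^6}\le\Lambda$ and
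$$\Big\|E(d)\Big(K-\sum_{j\le J}a_j\otimes b_j\Big)\Big\|\le\Lambda^{-2}.\tag{4.8}$$

*Step 2: composition.* Let $\theta=\Lambda^{-32}$ and $F_j=E(\theta)+E(\frac\theta2)a_j\otimes E(\frac\theta2)b_j$. Each $b_i$ belongs to $D(A^3)$ and vanishes on $\omega_1$. So, for $0\le t\le J\theta$,
$$|\langle E(t)a_j,b_i\rangle|\le C\|E(t)b_i-b_i\|_{C^1}\le C\Lambda J\theta .$$
Since $\Lambda J^2\theta\to0$, expanding the products gives
$$F_l\cdots F_k=E\big((l-k+1)\theta\big)+\sum_{k\le i\le j\le l}\gamma_{ji}\;E\big((l-j+\tfrac12)\theta\big)a_j\otimes E\big((i-k+\tfrac12)\theta\big)b_i ,$$
where $\gamma_{jj}=1$ and $|\gamma_{ji}|\le C\Lambda J\theta$ for $i<j$. All these products therefore have norm at most $CJ^2\Lambda\theta^{-2}\le\Lambda^{84}$. Moreover,
$$\Big\|E(d)\Big(F_J\cdots F_1-I-\sum_ja_j\otimes b_j\Big)E(d)\Big\|\le Cd^{-3}\Lambda^2J^3\theta\le\Lambda^{-2}.\tag{4.9}$$

Apply Proposition 4.1 to each pair $(a_j,b_j)$, with $\Lambda^{200}$ in place of $\Lambda$. Let $W$ consist of these $J$ stirrings, placed one after another in $(d,d+J\theta)$. Their propagators $F_j'$ satisfy $\|F_j'-F_j\|\le\Lambda^{-200}$.

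By the telescoping identity and induction on the number of factors, all products $F_l'\cdots F_k'$ have norm at most $2\Lambda^{84}$. The same identity then gives
$$\|F_J'\cdots F_1'-F_J\cdots F_1\|\le2J\Lambda^{168-200}\le\Lambda^{-2}.$$
Together with (4.7)–(4.9), this shows that $\|U_W(2d+J\theta,0)\|_{\mathcal L(H)}\le4\Lambda^{-2}$. Free evolution during the remaining time maps $H$ to $V$ with norm at most $Cd^{-1/2}$. This proves the first estimate.

The cost is at most $J\Lambda^{-200}$. Any $U_W(t,s)$ is a product of free evolutions, one product $F_l'\cdots F_k'$, and at most two incomplete factors. This gives the bound on $[W]$. ∎

## 5 Insensitizing controls for the Navier–Stokes system

The amplification inside the cells is only polynomial in $\Lambda$. This is what allows us to pass to the nonlinear system.

**Proposition 5.1.** *There is $P$ such that the following holds for all large $\Lambda$, with $W$ as in Proposition 4.2. If $\|u(0)\|_V\le\Lambda^{-P}$, then (4.1) has a strong solution on $[0,3d]$, and*
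$$\|u(3d)\|_V\le\Lambda^{-1}\|u(0)\|_V,\qquad\sup_{[0,3d]}\|u\|_V\le\Lambda^{-1}.$$

**Proof of Proposition 5.1.** Let $X=C([0,3d];V)\cap L^2(0,3d;D(A))$. Consider the linear equation
$$\psi_t+A\psi+\mathbb P\operatorname{div}(W\odot\psi)=g .$$
The bound on $[W]$ controls $\psi$ in $L^\infty(0,3d;H)$. It also gives, for any fixed $c>0$,
$$\|\operatorname{div}(W\odot\psi)\|\le c\|A\psi\|+C\Lambda^{2p_2}\|\psi\| .$$
Maximal regularity for the Stokes system then provides $p_3$ such that
$$\|\psi\|_X\le\Lambda^{p_3}\big(\|\psi(0)\|_V+\|g\|_{L^2(0,3d;H)}\big).$$
We also have $\|(u,\nabla)u'\|_{L^2_tL^2_x}\le C\|u\|_X\|u'\|_X$.

Take $P=3p_3+2$. The contraction principle gives a solution of (4.1) with $\|u\|_X\le2\Lambda^{p_3}\|u(0)\|_V$. It satisfies
$$\|u(3d)-U_W(3d,0)u(0)\|_V\le C\Lambda^{3p_3}\|u(0)\|_V^2\le\tfrac12\Lambda^{-1}\|u(0)\|_V .$$
Proposition 4.2 completes the proof. ∎

**Proof of Theorem 1.1.** Set $\Lambda_{j+1}=\Lambda_j^{1+1/P}$ and $d_j=(\log\Lambda_j)^{-1/8}$. For $\Lambda_0$ large,
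$$\sum_j3d_j=C(\log\Lambda_0)^{-1/8}\le T/2,\qquad\sum_j\Lambda_j^{-1}\le\varepsilon .$$
If $T,\varepsilon\le1/2$, we may take $\log\Lambda_0=C(T^{-8}+|\log\varepsilon|)$.

Let $t_j=T-\sum_{i\ge j}3d_i$. On $(t_j,t_{j+1})$, let $W$ be the translate of the stirring associated with $\Lambda_j$. Put $W=0$ for $t\le t_0$ and for $t\geq T$, and let $v=v_W$. Then property 1 holds. By the energy identity, $\|W(t)\|\le\Lambda_j^{-1}$ on $[t_j,t_{j+1}]$.

Suppose that a Leray–Hopf solution $y$ satisfies
$$\|y(s)\|_V\le\Lambda_0^{-P}\quad\text{at some good time }s\le t_0 .\tag{5.1}$$
The unforced strong solution with such small data is global, and its $V$-norm does not increase. So $\|y(t_0)\|_V\le\Lambda_0^{-P}$.

By Proposition 5.1 and induction, there is a strong solution $W+u$ on $[t_0,T)$ with
$$\|u(t_{j+1})\|_V\le\Lambda_j^{-1-P}=\Lambda_{j+1}^{-P},\qquad\|u\|_V\le\Lambda_j^{-1}\ \text{ on }[t_j,t_{j+1}] .$$
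By weak–strong uniqueness it coincides with $y$. Hence $\|y(t)\|\to0$ as $t\uparrow T$. The energy inequality, applied from good times tending to $T$, gives $y(t)=0$ for all $t\ge T$.

Finally, let $r=(T/2)^{1/2}\Lambda_0^{-P}$ and $\|y(0)\|\le r$. The force vanishes on $(0,T/2)$, so $\int_0^{T/2}\|y\|_V^2\le r^2/2$. Therefore (5.1) holds at some good time in $(0,T/2)$. ∎

**Proof of Theorem 1.2.** For $k\ge1$, take the control of Theorem 1.1 with $T=1$ and cost $2^{-k}\varepsilon$. Let $\delta_k$ be the corresponding threshold in (5.1). Place these controls one after another on intervals $[T_k-1,T_k]$. Before the $k$-th one, leave an interval without forcing, of length greater than $2(k+\varepsilon)^2\delta_k^{-2}$.

If $\|y(0)\|\le k$, the energy inequality gives $\|y(t)\|\le k+\varepsilon$ for all $t$, and then $\int_0^\infty\|y\|_V^2\le2(k+\varepsilon)^2$. So the unforced interval contains a good time at which $\|y\|_V\le\delta_k$. The previous proof gives $y(T_k)=0$, and shows that $T_k$ is a good time.

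From then on, weak–strong uniqueness shows that $y$ vanishes between the controls and equals the stirring during each of them. This field does not depend on $y(0)$. ∎

For Corollary 1, apply Theorem 1.2 with $k\ge R$ and $T_0=T_k$, and switch the control off after $T_0$. If $R$ is small, apply Theorem 1.1 instead. For Corollary 2, apply (5.1) with $s=0$.
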